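\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Absolutely continuous center foliations]{On absolutely continuous center foliations near partially hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which volume preserving $C^1$-small perturbations of a toral automorphism have an absolutely continuous center foliation. The center corresponds to the eigenvalues of modulus one; it may have any dimension and non-compact leaves. Volume has Lebesgue disintegration along the center exactly when center holonomies preserve, up to constants, the Gibbs measures on the strong leaves. For an ergodic automorphism with dense center leaves, this holds exactly when the sums of the stable and of the unstable Lyapunov exponents keep their linear values. As an application, a smooth symplectic perturbation of an ergodic non-Anosov automorphism of $\TT^4$, or of any Salem automorphism, is either smoothly conjugate to it or has a pathological center foliation.
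\end{abstract}

\maketitle

\section{Introduction}

This paper is about the validity of Fubini's theorem along center foliations whose leaves are non-compact and have dimension larger than one. The stable and unstable foliations of a $C^2$ partially hyperbolic diffeomorphism are always absolutely continuous. Shub and Wilkinson \cite{SW} found that the center foliation can robustly be \emph{pathological}: a set of positive, even full, volume meets every leaf in a null set. F.~Rodriguez Hertz, J.~Rodriguez Hertz and Ures \cite{RRU} posed the problem of characterizing the systems whose center foliation is absolutely continuous, at least for center dimension one.

For one-dimensional centers there are several answers. Avila, Viana and Wilkinson showed that absolute continuity forces smoothness near time-one maps of geodesic flows on negatively curved surfaces \cite{AVW1}, and for accessible systems with circle leaves in dimension three \cite{AVW2}. Gogolev \cite{Go} gave a criterion in terms of periodic data for Anosov maps of $\TT^3$. For compact leaves of any dimension, Damjanovi\'c and Xu \cite{DX} obtained regularity of the center foliation under bunching, when the strong bundles are one-dimensional and the center holonomies are also absolutely continuous.

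The basic examples with non-compact center leaves of higher dimension are the perturbations of ergodic non-Anosov toral automorphisms. For a two-dimensional center, their ergodicity and Lyapunov exponents were studied in \cite{RH}, \cite{AV}, \cite{AU}. Gogolev, Kalinin and Sadovskaya \cite{GKS} proved rigidity theorems in every center dimension, starting from a \emph{smooth} center foliation or from a bi-H\"older conjugacy. To our knowledge, absolute continuity had not been characterized for any such automorphism with dense center leaves.

There are two difficulties. First, two points of a center leaf may drift apart under iteration. The invariance principle for center conditional measures \cite{Le}, \cite{AV}, \cite{TY} was extended to non-compact leaves by Crovisier and Poletti \cite{CP}, but only when all iterates are uniform quasi-isometries of the leaves, and it fails without some such hypothesis \cite{TZ}. Second, the usual source of pathology is a non-zero sum of center exponents, and this sum vanishes for every symplectic map.

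We solve the characterization problem in a $C^1$ neighborhood of every partially hyperbolic toral automorphism, the center being given by the eigenvalues of modulus one (Theorems \ref{thm:general} and \ref{thm:dense}). The perturbation need not be ergodic or accessible, and nothing is assumed about its center exponents. For symplectic maps the characterization leads to the following dichotomy (see Section \ref{sub:precise} for the definitions and the precise statement).

\begin{maintheorem}\label{thm:intro}
A $C^\infty$ symplectic diffeomorphism which is $C^1$-close to an ergodic non-Anosov automorphism of $\TT^4$, or more generally to a Salem automorphism of $\TT^d$, is either $C^\infty$ conjugate to that automorphism or has a pathological center foliation.
\end{maintheorem}

In the dichotomies of \cite{AVW1}, \cite{AVW2}, \cite{DX} the rigid alternative still contains an infinite-dimensional family of smooth conjugacy classes. Here it is a single class. The conclusion seems to be new even when the center foliation is assumed smooth: the smooth conjugacy results of \cite{GKS} require a bi-H\"older conjugacy, or else a two-dimensional center, a perturbation small in $C^5$ or $C^{22}$, and a condition such as non-accessibility.

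The main new tool is an invariance principle which tolerates polynomial drift along the center (Proposition \ref{prop:IP}). As in \cite{Le}, \cite{TY}, \cite{CP}, we show that a failure of holonomy invariance produces entropy at a linear rate. To handle the drift during $n$ iterates, we blur the center coordinate at a scale polynomial in $n$. This costs only $O(\log n)$ units of information.

\section{Setting and statements}

\subsection{Perturbations of toral automorphisms}
Let $L\in GL(d,\ZZ)$. Write $\RR^d=V^s\oplus V^c\oplus V^u$ for the splitting into generalized eigenspaces with eigenvalues of modulus $<1$, $=1$ and $>1$. We always assume that the three spaces are non-zero. Recall that $L$ is ergodic if and only if no eigenvalue is a root of unity. We say that $L$ has \emph{dense center leaves} if $V^c+\ZZ^d$ is dense in $\RR^d$. Both properties hold when the characteristic polynomial is irreducible.

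Throughout, $f$ is a $C^2$ diffeomorphism of $\TT^d$ which preserves the Lebesgue measure $m$ and is sufficiently $C^1$-close to $L$. Unless stated otherwise, the required closeness depends only on $L$. By \cite{HPS}, $f$ has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ close to the linear one, and invariant foliations $W^s,W^u,W^c,W^{cs},W^{cu}$. For $*=s,u$ put
$$J^*(x)=|\det D_xf|_{E^*}|,\qquad \Lambda^*(f)=\int\log J^*\,dm .$$
The \emph{Gibbs measure} on $W^u(x)$ is
\begin{equation}\label{eq:gibbs}
m^u_x=\Delta(x,\cdot)\,\vol_{W^u(x)},\qquad \Delta(x,y)=\prod_{j\ge1}\frac{J^u(f^{-j}x)}{J^u(f^{-j}y)} .
\end{equation}
Replacing $f$ by $f^{-1}$ defines $m^s_x$.

\subsection{Pathological center foliation and precise statement of Theorem \ref{thm:intro}}\label{sub:precise}

\begin{definition}
The foliation $W^c$ is \emph{pathological} if some Borel set of positive volume meets every center leaf in a set of zero leaf volume. We say that $m$ has \emph{Lebesgue disintegration} along $W^c$ if its conditional measures on center plaques are equivalent to leaf volume.
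\end{definition}

Thus $W^c$ is non-pathological exactly when almost all conditional measures are absolutely continuous with respect to leaf volume. This is a priori weaker than Lebesgue disintegration.

We call $L$ a \emph{Salem automorphism} if it is ergodic and $\dim V^s=\dim V^u=1$. By Kronecker's theorem each irreducible factor of its characteristic polynomial has a root outside the unit circle, so this polynomial is irreducible. It has a root of modulus one, so it is reciprocal, and $L$ preserves a constant symplectic form. Every ergodic non-Anosov automorphism of $\TT^4$ is a Salem automorphism, and there are examples in every even dimension $d\ge4$.

\begin{prop}[Precise statement of Theorem \ref{thm:intro}]\label{prop:precise}
Let $L$ be a Salem automorphism preserving a constant symplectic form $\omega$. For every $C^\infty$ diffeomorphism $f$ which preserves $\omega$ and is sufficiently $C^1$-close to $L$, exactly one of the following holds:
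\begin{enumerate}
\item $W^c$ is pathological;
\item $f$ is conjugate to $L$ by a $C^\infty$ diffeomorphism.
\end{enumerate}
\end{prop}

\subsection{Characterization of absolute continuity}
Lift the foliations to $\RR^d$. For $y\in W^c(x)$ and $*=s,u$, sliding along center leaves defines the \emph{center holonomy} $W^*(x)\to W^*(y)$; see Section \ref{sub:coordinates}.

\begin{maintheorem}\label{thm:general}
The measure $m$ has Lebesgue disintegration along $W^c$ if and only if, for all $x$, all $y\in W^c(x)$ and $*=s,u$, the center holonomy sends $m^*_x$ to a constant multiple of $m^*_y$.
\end{maintheorem}

When the center leaves are dense, the condition reduces to two numerical equalities.

\begin{maintheorem}\label{thm:dense}
Suppose that $L$ is ergodic and has dense center leaves. The following are equivalent:
\begin{enumerate}
\item $W^c$ is not pathological;
\item $m$ has Lebesgue disintegration along $W^c$;
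\item $\Lambda^s(f)=\Lambda^s(L)$ and $\Lambda^u(f)=\Lambda^u(L)$;
\item for $*=s,u$ there is a continuous function $\varphi^*$ on $\TT^d$ such that $\log J^*=\Lambda^*(L)+\varphi^*\circ f-\varphi^*$.
\end{enumerate}
\end{maintheorem}

\begin{coro}\label{cor:open}
Suppose in addition that $L$ preserves a constant symplectic form, and let $2\le r\le\infty$. Among the $C^r$ symplectic diffeomorphisms which are $C^1$-close to $L$, those with pathological center foliation form a $C^1$-open and $C^r$-dense set.
\end{coro}

\begin{maintheorem}\label{thm:smooth}
Let $L$ be a Salem automorphism and $r\ge1$ an integer. If $f$ is $C^\infty$ and $C^1$-close to $L$, depending on $r$, then $W^c$ is either pathological or a $C^r$ foliation.
\end{maintheorem}

\begin{remark}
If $f$ is ergodic and $W^c$ is pathological, then a union of iterates gives a set of \emph{full} volume which meets every center leaf in a null set. Ergodicity is automatic when $L$ is ergodic, $\dim V^c=2$ and $f$ is $C^{22}$-close to $L$ \cite{RH}, \cite{AU}.
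\end{remark}

\begin{remark}
Theorem \ref{thm:intro} does not extend to all the automorphisms of Corollary \ref{cor:open}. Let $A$ be a Salem automorphism of $\TT^4$ with real eigenvectors $e^s,e^u$. Consider the symplectic map
$$f(q,p)=\big(Aq,\,(A^T)^{-1}(p+\nabla U(q))\big)$$
of $\TT^8$, where $U$ is $C^2$-small, $\nabla U(0)=0$ and $D^2U(0)(e^s,e^u)\neq0$. Its derivative is block triangular, so (3) of Theorem \ref{thm:dense} holds and $W^c$ is not pathological. But $D_0f$ is not diagonalizable, so $f$ is not $C^1$ conjugate to $A\times(A^T)^{-1}$.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:basic} lists the facts we quote. In Section \ref{sec:prelim} we introduce coordinates along the leaves and an auxiliary Markov chain. Section \ref{sec:general} contains the invariance principle and the proof of Theorem \ref{thm:general}. Theorem \ref{thm:dense} and Corollary \ref{cor:open} are proved in Section \ref{sec:dense}, and Theorems \ref{thm:smooth} and \ref{thm:intro} in Section \ref{sec:symp}.

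\section{Basic notions and definitions}\label{sec:basic}

We write $\mu\propto\nu$ if two measures are positive multiples of each other. Constants $C$ may depend on $f$ and may change from line to line.

\subsection{Regularity of invariant foliations}
We use the following classical results.

\smallskip
(F1) The foliations $W^s$ and $W^u$ are absolutely continuous, with locally bounded holonomy Jacobians \cite{BP}. The conditional measures of $m$ on their plaques are proportional to the Gibbs measures \cite{PS}. The product \eqref{eq:gibbs} converges uniformly on local leaves. If $f$ is $C^\infty$, then $\Delta(x,\cdot)$ is uniformly $C^\infty$ on local leaves.

(F2) Since $f$ is close to $L$, it is center bunched. Hence $W^u$ is a $C^1$ foliation inside each center-unstable leaf, and $W^s$ inside each center-stable leaf \cite{PSW}. In particular the stable and unstable holonomies between center leaves are $C^1$ diffeomorphisms.

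(F3) If $f$ is $C^\infty$ and $\|D_xf^n|_{E^{s}\oplus E^c}\|^{k}\,\|(D_xf^n|_{E^u})^{-1}\|\to0$ uniformly as $n\to\infty$, then the leaves of $W^{cs}$ are uniformly $C^k$ \cite{HPS}. The same holds for $W^{cu}$, with $f^{-1}$ in place of $f$.

(F4) A function which is uniformly $C^{r+1}$ along two transverse continuous foliations of complementary dimensions, with uniformly $C^{r+1}$ leaves, is $C^r$. This is a weak form of Journ\'e's lemma \cite{J}.

\subsection{Mutual information}
For random variables with values in standard Borel spaces, $I(X;Y\mid Z)\ge0$ denotes conditional mutual information; see \cite{Gr}. It is the expectation of the \emph{information density}: the logarithm of the density of the law of $X$ given $(Y,Z)$ with respect to the law of $X$ given $Z$, evaluated at $X$. This density is symmetric in $X$ and $Y$. We have the chain rule
$$I(X,X';Y\mid Z)=I(X;Y\mid Z)+I(X';Y\mid X,Z).$$
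The quantity $I(X;Y\mid Z)$ does not increase when $X$ is replaced by a function of $(X,Z)$. It vanishes exactly when $X$ and $Y$ are independent given $Z$.

If $\eta$ is a centered Gaussian vector in $\RR^q$ with covariance $R^2\,\mathrm{Id}$, independent of $(\theta,Y,Z)$, then
\begin{equation}\label{eq:gauss}
I(\eta-\theta;Y\mid Z)\le I(\eta-\theta;\theta)\le\frac q2\log\Big(1+\frac{\EE|\theta|^2}{qR^2}\Big).
\end{equation}
The first inequality follows from the chain rule. The second is the capacity bound for the Gaussian channel \cite{CT}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear coordinates along the leaves}\label{sub:coordinates}
Use a Euclidean norm adapted to $L$ for which $V^s,V^c,V^u$ are orthogonal, and let $P^s,P^c,P^u$ be the projections. Lift $f$ to $\RR^d$. Since $f^{\pm1}-L^{\pm1}$ is bounded and the powers of $L|_{V^c}$ grow polynomially, there is $D\geq 1$ such that
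\begin{equation}\label{eq:drift}
|P^c(f^nx-f^ny)|\le C(1+|n|)^D\big(1+|P^c(x-y)|\big)\qquad(x,y\in\RR^d,\ n\in\ZZ).
\end{equation}
If $L$ is diagonalizable we can take $D=1$. The limits
$$H^u=\lim_{n\to\infty}L^{-n}P^uf^n,\qquad H^s=\lim_{n\to\infty}L^{n}P^sf^{-n}$$
are uniform, $H^*-P^*$ is continuous and periodic, and $H^*\circ f=L\circ H^*$. Put $H=(H^s,H^u)$. The following lemma is well known.

\begin{lemma}\label{lem:H}
The fibers of $H^u$, $H^s$ and $H$ are the leaves of $W^{cs}$, $W^{cu}$ and $W^c$ respectively. For $*=s,u$, the map $H^*$ sends each leaf of $W^*$ homeomorphically onto $V^*$. The map $(H,P^c)$ is a homeomorphism of $\RR^d$.
\end{lemma}

\begin{proof}
The lifted leaves are complete and tangent to narrow cones. So they are graphs, with small Lipschitz constant, over the corresponding linear spaces. In particular an unstable leaf and a center-stable leaf meet exactly once, and a center-stable leaf and a center-unstable leaf meet in exactly one center leaf.

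The map $H^u$ is constant on center-stable leaves, because $f^n$ expands them more slowly than $L^{-n}$ contracts $V^u$. If $y\in W^u(x)$ and $H^ux=H^uy$, then $P^u(f^nx-f^ny)$ is bounded for $n\geq0$, so $x=y$. On an unstable leaf $H^u$ is a bounded perturbation of the homeomorphism $P^u$, hence proper and onto. This proves the claims for $H^u$, and those for $H^s$ are symmetric. Finally, $(H,P^c)$ is a proper continuous bijection.
\end{proof}

For $t\in V^u$ let $u_tx$ be the point of $W^u(x)$ with $H^u(u_tx)=H^u(x)+t$. Define $s_r$ for $r\in V^s$ in the same way. For $v\in V^c$ let $c_vx$ be the point of $W^c(x)$ with $P^c(c_vx)=P^cx+v$. These are continuous actions of $V^u$, $V^s$ and $V^c$. They commute with $\ZZ^d$, so they also act on $\TT^d$. We have
$$f\circ u_t=u_{Lt}\circ f,\qquad f\circ s_r=s_{Lr}\circ f,\qquad H(s_ru_tx)=H(x)+(r,t).$$
By (F2), $u_t$ and $s_r$ map center leaves onto center leaves by $C^1$ diffeomorphisms. If $y\in W^c(x)$, the center holonomy $W^u(x)\to W^u(y)$ is $u_tx\mapsto u_ty$. With $W_0=H^{-1}(0)$, the map
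\begin{equation}\label{eq:Phi}
\Phi:V^s\times V^u\times W_0\to\RR^d,\qquad \Phi(r,t,y)=s_ru_ty,
\end{equation}
is a homeomorphism.

\subsection{Gibbs measures in coordinates}
Let $S^u_x$ be the measure on $V^u$ which corresponds to $m^u_x$ under $t\mapsto u_tx$, and define $S^s_x$ similarly. We omit the superscript $u$ when no confusion can arise. Each $S_x$ is a Radon measure of full support, and $x\mapsto S_x$ is vaguely continuous. The function $\Delta$ is a multiplicative cocycle on each leaf, and
\begin{equation}\label{eq:Delta}
\Delta(fx,fy)=\Delta(x,y)\,J^u(x)/J^u(y).
\end{equation}
Hence, for $e\in V^u$ and every test function $\phi$,
\begin{equation}\label{eq:S}
\int\phi(t-e)\,dS_x(t)=\Delta(x,u_ex)\int\phi\,dS_{u_ex},\qquad S_{fx}=J^u(x)\,L_*S_x .
\end{equation}
Write $x\approx y$ if $y\in W^c(x)$, $S^u_x\propto S^u_y$ and $S^s_x\propto S^s_y$. On $\RR^d$ this is a closed equivalence relation, invariant under $f^{\pm1}$ and $\ZZ^d$. The condition in Theorem \ref{thm:general} says that $x\approx y$ whenever $y\in W^c(x)$.

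\subsection{A Markov chain along unstable leaves}\label{sub:chain}
Let $x\in\TT^d$ have law $m$. Let $\xi_0,\xi_1,\dots$ be uniformly distributed in the closed unit ball of $V^u$, with all these variables independent. Write $\xi^n=(\xi_0,\dots,\xi_{n-1})$ and $\xi=(\xi_j)_{j\ge0}$. Put
$$\zeta_j=\sum_{i\ge0}L^{-i}\xi_{j+i},\qquad z_j=u_{-\zeta_j}(f^jx).$$
The process $(f^jx,z_j,\xi_j)_{j\ge0}$ is stationary, and
\begin{equation}\label{eq:chain}
z_{j+1}=f(u_{\xi_j}z_j),\qquad (z_j,\xi_j,\xi_{j+1},\dots)\text{ is independent of }\xi^j .
\end{equation}
The variable $\zeta_0=\xi_0+L^{-1}\zeta_1$ is bounded. Its density $p$ is the convolution of a bounded function with an integrable one, so it is continuous. Moreover $p(0)>0$. Fix an open ball $B_0\subset V^u$ about $0$ on which $p>0$, and set
$$w(z)=\int p\,dS_z,\qquad Q_z=\frac{p\,S_z}{w(z)},\qquad\delta=|\det L|_{V^u}| .$$
Both $w>0$ and $Q_z$ depend continuously on $z$.

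\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item The law of $\zeta_0$ given $z_0=z$ is $Q_z$.
\item The law of $\xi^n$ given $z_0$ has a density between $e^{-Cn}$ and $e^{Cn}$ with respect to the law of $\xi^n$.
\item $I(z_0;\xi^n)=n\iota$, where $\iota=\Lambda^u(L)-\Lambda^u(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $z_0$ lies in a small open set, $x$ lies in a fixed foliation box of $W^u$, which we may take in $\RR^d$. Condition on the plaque and use $H^u$ as a coordinate on it. By (F1), the joint law of the coordinates $h$ of $x$ and $h'$ of $z_0$ is proportional to $p(h-h')\,dh'\,d\nu(h)$, where $\nu$ is the Gibbs measure of the plaque. This gives (1).

Given $\zeta_0=t$, the variable $\xi_0$ is independent of $z_0$ and has density $\delta\,p(L(t-e))/p(t)$ at $e$ with respect to its own law. By (1) and \eqref{eq:S}, its density given $z_0=z$ is
$$k(z,e)=\frac{\delta}{w(z)}\int p(L(t-e))\,dS_z(t)=\frac{\delta\,\Delta(z,u_ez)\,w(fu_ez)}{J^u(u_ez)\,w(z)} .$$
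This is a positive continuous function on a compact set. By \eqref{eq:chain}, the pairs $(z_0,\xi^j)$ and $(z_j,\xi^j)$ determine each other, and the density of $\xi_j$ given either of them is $k(z_j,\cdot)$. So the density in (2) is $\prod_{j<n}k(z_j,\xi_j)$. This proves (2) and gives $I(z_0;\xi^n)=n\,\EE\log k(z_0,\xi_0)$. By \eqref{eq:Delta},
$$k(z_0,\xi_0)=\frac{\delta}{J^u(x)}\cdot\frac{\Delta(fx,z_1)\,w(z_1)}{\Delta(x,z_0)\,w(z_0)},$$
and (3) follows from stationarity.
\end{proof}

The number $\iota$ is the Furstenberg entropy \cite{Fu} of the reversed chain. Its non-negativity, and the equality case below, are versions of results in \cite{SX}, \cite{MT}, \cite{SY}.

\begin{coro}\label{cor:leb}
The following are equivalent: \textup{(i)} $\Lambda^u(f)=\Lambda^u(L)$; \textup{(ii)} $S^u_x\propto dt$ for every $x$; \textup{(iii)} $\log J^u-\Lambda^u(L)$ is a continuous coboundary. The same holds with $s$ in place of $u$.
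\end{coro}

\begin{proof}
If $\iota=0$, then $z_0$ is independent of $\xi$, so $Q_{z_0}=p\,dt$ almost surely. The law of $z_0$ has full support, so $S_z\propto dt$ on $B_0$ for every $z$. Applying this at $f^{-n}x$ gives $S_x\propto dt$ on $L^nB_0$ for all $n$, which is (ii). If $S_x=a(x)\,dt$, then $a$ is continuous and positive, and \eqref{eq:S} gives $J^u=\delta\,(a\circ f)/a$. This is (iii), which clearly implies (i).
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

\subsection{An invariance principle with polynomial drift}

\begin{prop}\label{prop:IP}
If $W^c$ is not pathological, there is a set $G\subset\TT^d$ of full volume such that $x\approx y$ for all $x,y\in G$ on the same center leaf.
\end{prop}

\begin{proof}
By symmetry it suffices to treat $S^u$. We keep the notation of Section \ref{sub:chain}. Let $\eta_0,\eta_1,\dots$ be standard Gaussian vectors in $V^c$, independent of each other and of $(x,\xi)$. Put
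$$y_j=c_{\eta_j}z_j,\qquad \alpha(n)=I(y_0;\xi^n),\qquad\beta(n)=I(\eta_0;\xi^n\mid y_0).$$
The pairs $(y_0,\eta_0)$ and $(z_0,\eta_0)$ determine each other. Hence
\begin{equation}\label{eq:same}
\text{the law of $\xi$ given $(y_0,\eta_0)$ is the law of $\xi$ given $z_0$.}
\end{equation}
The chain rule and Lemma \ref{lem:chain} now give
\begin{equation}\label{eq:ab}
\alpha(n)+\beta(n)=n\iota .
\end{equation}
We will show that $\beta$ vanishes.

\medskip
\textbf{Step 1: $\beta(n)=o(n)$.}
We claim that the law of $\eta_0$ given $(y_0,\xi)$ is absolutely continuous on $V^c$. Fix $\xi$, lift $x$ to $[0,1)^d$, and define the lifts $\tilde z=u_{-\zeta_0}x$ and $\tilde y=c_{\eta_0}\tilde z$. Since $W^c$ is not pathological, the law of $P^cx$ given $H(x)$ is absolutely continuous. By (F2), so is the law of $P^c\tilde z$ given $H(\tilde z)=H(\tilde y)$. Therefore, given $H(\tilde y)$, the pair
$$(P^c\tilde y,\eta_0)=(P^c\tilde z+\eta_0,\eta_0)$$
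has an absolutely continuous law on $V^c\times V^c$. So the law of $\eta_0$ given $\tilde y$ is absolutely continuous. As $y_0$ has countably many lifts, the claim follows.

Let $\phi_n$ be the density of $\eta_0$ given $(y_0,\xi^n)$, for $0\le n\le\infty$, where $\xi^\infty=\xi$. For almost every $v\in V^c$, the martingale convergence theorem gives $\phi_n(v)\to\phi_\infty(v)$ almost surely. By Fubini's theorem and the claim, this also holds at $v=\eta_0$. Hence the information densities
$$i_n=\log\frac{\phi_n(\eta_0)}{\phi_0(\eta_0)},\qquad \EE\, i_n=\beta(n),$$
converge almost surely to a finite limit.

By symmetry, $e^{i_n}$ is also the ratio of the densities of $\xi^n$ given $(y_0,\eta_0)$ and given $y_0$. The first lies between $e^{-Cn}$ and $e^{Cn}$ by \eqref{eq:same} and Lemma \ref{lem:chain}(2). The second is an average of the first. So $|i_n|\le2Cn$, and $\beta(n)/n\to0$ by dominated convergence.

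\medskip
\textbf{Step 2: a coarse observation loses $O(\log n)$ information.}
Fix $N\geq1$ and let $n=MN$ with $M\ge2$. Put $R=n^{D+1}$, with $D$ as in \eqref{eq:drift}. Let $\eta$ be a centered Gaussian vector in $V^c$ with covariance $R^2\,\mathrm{Id}$, independent of everything else, and let $Y=c_\eta z_0$. Then $y_0=c_{\eta_0-\eta}Y$, and $\eta_0$ is independent of $(\eta,\xi,Y)$. By \eqref{eq:gauss},
\begin{equation}\label{eq:step2}
\alpha(n)\le I(Y;\xi^n)+I(\eta_0-\eta;\xi^n\mid Y)\le I(Y;\xi^n)+C\log n .
\end{equation}

\medskip
\textbf{Step 3: the coarse observation is almost subadditive.}
Let $j\in\{0,N,\dots,n-N\}$ and $b_j=(\xi_j,\dots,\xi_{j+N-1})$. The chain rule gives
\begin{equation}\label{eq:split}
I(Y;b_j\mid\xi^j)\le I(y_j;b_j\mid\xi^j)+I(Y;b_j\mid y_j,\xi^j).
\end{equation}
The first term on the right equals $\alpha(N)$, by \eqref{eq:chain} and stationarity.

For the second term, write $z_0=g(z_j)$, where
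$$g=u_{-t}\circ f^{-j},\qquad t=\sum_{i<j}L^{-i}\xi_i .$$
The map $g$ depends only on $\xi^j$ and preserves $W^c$. Since $t$ is uniformly bounded, $u_{-t}$ moves points of $\RR^d$ by a bounded amount. Applying \eqref{eq:drift} to lifts of $z_j$ and $c_{\eta_j}z_j$, we get
$$g(y_j)=c_\theta z_0,\qquad|\theta|\le Cn^D(1+|\eta_j|),$$
where $\theta$ is a function of $(x,\xi,\eta_j)$. So $Y=c_{\eta-\theta}\,g(y_j)$ is a function of $(\eta-\theta,y_j,\xi^j)$. By \eqref{eq:gauss}, the second term in \eqref{eq:split} is at most $Cn^{2D}/R^2=Cn^{-2}$.

Summing \eqref{eq:split} over $j$ gives $I(Y;\xi^n)\le M\alpha(N)+C$. Together with \eqref{eq:step2} and \eqref{eq:ab}, this yields
$$M\beta(N)\le\beta(MN)+C\log(MN).$$
Let $M\to\infty$. By Step 1, $\beta(N)=0$ for every $N$.

\medskip
\textbf{Step 4: conclusion.}
It follows that $\xi$ and $\eta_0$ are independent given $y_0$. Let $Q'_y$ be a Borel version of the law of $\zeta_0$ given $y_0=y$. By \eqref{eq:same} and Lemma \ref{lem:chain}(1), $Q_{z_0}=Q'_{y_0}$ almost surely. So $z_0$ almost surely belongs to
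$$\widehat G=\{z:\ Q_z=Q'_{c_vz}\text{ for Lebesgue almost every }v\in V^c\}.$$
Two points of $\widehat G$ on the same center leaf have the same $Q$.

The set $G'$ of points $x$ such that $u_{-t}x\in\widehat G$ for Lebesgue almost every $t\in B_0$ has full volume. If $x,y\in G'$ lie on the same center leaf, so do $u_{-t}x$ and $u_{-t}y$. Hence $Q_{u_{-t}x}=Q_{u_{-t}y}$ for almost every $t\in B_0$. By continuity $Q_x=Q_y$, so $S_x\propto S_y$ on $B_0$. Take $G=\bigcap_{n\ge0}f^nG'$. For $x,y\in G$ on the same center leaf, \eqref{eq:S} gives $S_x\propto S_y$ on $L^nB_0$ for all $n$, hence on $V^u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
Suppose that $m$ has Lebesgue disintegration. Then the lift of $G$ is dense in $W^c(x)$ for almost every $x\in\RR^d$. Since $\approx$ is closed, $x\approx c_vx$ for such $x$ and all $v$, and then for all $x$ and $v$.

Conversely, suppose that $x\approx y$ whenever $y\in W^c(x)$. Apply (F1) to $W^s$ and the $C^1$ transversal $\{H^s=0\}$. Then apply (F2) to $W^u$ inside this transversal. We find that in the coordinates \eqref{eq:Phi} the measure $m$ is equivalent to
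$$dS^s_{u_ty}(r)\,dS^u_y(t)\,d\vol_{W_0}(y).$$
Fix $o\in W_0$. By hypothesis $S^u_y\propto S^u_o$ and $S^s_{u_ty}\propto S^s_{u_to}$. So $m$ is equivalent to the product of $\vol_{W_0}$ with a measure in the variables $(r,t)$. Its conditional measure on the leaf $H^{-1}(r,t)$ is therefore equivalent to $(s_ru_t)_*\vol_{W_0}$, which is equivalent to leaf volume by (F2). \qed

\section{Proof of Theorem \ref{thm:dense} and Corollary \ref{cor:open}}\label{sec:dense}

In this section $L$ is ergodic and has dense center leaves.

\begin{prop}\label{prop:leb}
If $W^c$ is not pathological, then $S^s_x$ and $S^u_x$ are multiples of Lebesgue measure for every $x$.
\end{prop}

Under Lebesgue disintegration this would follow quickly from Theorem \ref{thm:general}. The point is that the conditional measures might not have full support in the leaves. The use of lattice stabilizers in Step 3 follows \cite{RH}. Dense center leaves were used to produce translations of the strong leaves in \cite{LS} and \cite{GKS}.

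\begin{proof}
We work in $\RR^d$. Let $\mathcal G$ be the group generated by all $u_t$ and $s_r$. Write $x\sim y$ if $gx\approx gy$ for every $g\in\mathcal G$. This is a closed equivalence relation, invariant under $\mathcal G$, $\ZZ^d$ and $f^{\pm1}$. Each class lies in a center leaf. Call a class \emph{large} if it has positive leaf volume.

\medskip
\textbf{Step 1: almost every point has a large class.}
Let $G_0$ be the lift of the set in Proposition \ref{prop:IP}. Let $G_{k+1}$ consist of the points $x\in G_k$ such that $u_tx\in G_k$ for $S^u_x$-almost every $t$, and $s_rx\in G_k$ for $S^s_x$-almost every $r$. By (F1) all these sets have full measure.

We claim that $gx\approx gy$ whenever $x,y\in G_k$ lie on the same center leaf and $g$ is a product of $k$ generators. For $k=0$ this is Proposition \ref{prop:IP}. Assume it for $k$, let $g$ be a product of $k$ generators, and let $x,y\in G_{k+1}$ lie on the same leaf. Since $S^u_x\propto S^u_y$, both $u_tx$ and $u_ty$ belong to $G_k$ for a dense set of $t$. For these $t$ we have $gu_tx\approx gu_ty$, and by closedness this holds for all $t$. The same applies to $s_r$, which proves the claim.

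So the intersection of $\bigcap_kG_k$ with a center leaf lies in a single class. For the leaf through almost every point this intersection has positive leaf volume, because $W^c$ is not pathological.

\medskip
\textbf{Step 2: saturation of large classes.}
A leaf contains at most countably many large classes, and $\mathcal G$ maps large classes onto large classes by (F2). Suppose that $g\in\mathcal G$ preserves a center leaf. Write $g$ as a product of maps $u_{t_i}$ and $s_{r_i}$; then $\sum t_i=0$ and $\sum r_i=0$. Multiplying all the parameters by $\tau\in[0,1]$ gives a path $g_\tau$ from the identity to $g$, and each $g_\tau$ preserves every center leaf. If $x$ has a large class, the path $\tau\mapsto g_\tau x$ is covered by countably many disjoint closed sets, namely the large classes of $W^c(x)$. By Sierpi\'nski's theorem, an interval has no non-trivial countable partition into closed sets. Hence $gx\sim x$.

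Call \emph{sheet} a set $B=\mathcal GK$, where $K$ is a large class. By the above, a sheet meets each center leaf in exactly one class. So $B=\Phi(V^s\times V^u\times(B\cap W_0))$ is closed. There are countably many sheets, they are pairwise disjoint, and they are permuted by $f$ and by $\ZZ^d$. By Step 1 the sheets of positive volume cover almost all of $\RR^d$. By continuity, it suffices to prove the proposition at the points of one such sheet $B$.

\medskip
\textbf{Step 3: the stabilizer $\Gamma$ of $B$ in $\ZZ^d$ has finite index.}
Let $\pi:\RR^d\to\TT^d$ be the projection. The images of two sheets under $\pi$ are equal or disjoint, and $m(\pi B)>0$. So $f^kB=B+\gamma_0$ for some $k\ge1$ and $\gamma_0\in\ZZ^d$. The lift $F=f^k-\gamma_0$ preserves $B$, whence $L^k\Gamma=\Gamma$.

Suppose that $\Gamma$ does not span $\RR^d$. Then $L^k$ induces an automorphism of the non-trivial torus obtained by dividing out the span of $\Gamma$. None of its eigenvalues is a root of unity, so by Kronecker's theorem it has an eigenvalue $\sigma$ with $|\sigma|>1$. Thus there is a non-zero linear form $\ell:\RR^d\to\mathbb C$ which vanishes on $\Gamma$ and satisfies $\ell\circ L^k=\sigma\ell$. Necessarily $\ell=\ell\circ P^u$. The function
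$$\psi=\ell\circ H^u+\frac{\ell(\gamma_0)}{1-\sigma}$$
is $\Gamma$-invariant and satisfies $\psi\circ F=\sigma\psi$. Its restriction to $B$ descends to $B/\Gamma=\pi B$. By Poincar\'e recurrence, $\psi=0$ almost everywhere on $B$. But $B$ is a union of unstable leaves, and $\psi(u_tx)=\psi(x)+\ell(t)$. By (F1) we get $\ell=0$ on $V^u$, a contradiction.

\medskip
\textbf{Step 4: translation invariance.}
The measure $S_x/w(x)$ is constant on each set $B\cap H^{-1}(r,t)$. Its value is a continuous function of $(r,t)$, as one sees by evaluating at $\Phi(r,t,y)$ for a fixed $y\in B\cap W_0$. This function is invariant under translation by $(P^s,P^u)\Gamma$. That group is dense, by Step 3 and the density of center leaves. So $S_x/w(x)$ equals a fixed measure $S$ for all $x\in B$.

By \eqref{eq:S}, every translate of $S$ is proportional to $S$. Hence $S\propto e^{\chi(t)}dt$ for a linear form $\chi$. Since $FB=B$, we also have $L^k_*S\propto S$, which forces $\chi=0$. The same argument applies to $S^s$.
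\end{proof}

\subsection{Proof of Theorem \ref{thm:dense}}
By Corollary \ref{cor:leb}, each of (3) and (4) is equivalent to the conclusion of Proposition \ref{prop:leb}. That proposition shows that (1) implies this conclusion. The conclusion implies (2) by Theorem \ref{thm:general}, and (2) implies (1). \qed

\subsection{Proof of Corollary \ref{cor:open}}
The functions $\Lambda^s,\Lambda^u$ are continuous in the $C^1$ topology, so openness follows from (3). Suppose that $W^c$ is not pathological for $f$. Since $\det(L-\mathrm{Id})\ne0$, the map $f$ has a fixed point $o$, and $J^u(o)=\delta$ by (4). The spaces $E^s(o)$ and $E^u(o)$ are isotropic and symplectically orthogonal to $E^c(o)$. So there is a smooth Hamiltonian flow $h_\tau$ fixing $o$ whose derivative at $o$ is $e^{-\tau}$, $1$, $e^{\tau}$ on $E^s(o)$, $E^c(o)$, $E^u(o)$ respectively. For small $\tau\neq0$ the map $h_\tau\circ f$ violates (4) at $o$. \qed

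\section{Proof of Theorems \ref{thm:smooth} and \ref{thm:intro}}\label{sec:symp}

Now $L$ is a Salem automorphism, $f$ is $C^\infty$, and $W^c$ is not pathological. Choose eigenvectors with $Le^u=\lambda e^u$ and $Le^s=\lambda^{-1}e^s$, and use them to identify $V^u$ and $V^s$ with $\RR$. Since $L$ is an isometry of $V^c$ for a suitable norm,
\begin{equation}\label{eq:eps}
\|Df^n|_{E^c}\|\le Ce^{\varepsilon|n|}\qquad(n\in\ZZ),
\end{equation}
where $\varepsilon>0$ is as small as we wish if $f$ is sufficiently $C^1$-close to $L$.

\subsection{Proof of Theorem \ref{thm:smooth}}
The theorem follows from the next lemma. We pass from regularity along the strong leaves to regularity of the foliation by Journ\'e's lemma, as in \cite{AVW1}, \cite{DX}.

\begin{lemma}\label{lem:reg}
If \eqref{eq:eps} holds with $(r+1)\varepsilon<\log|\lambda|$, then $H$ is a $C^r$ submersion, with $\ker dH^u=E^s\oplus E^c$ and $\ker dH^s=E^c\oplus E^u$.
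\end{lemma}

\begin{proof}
By Theorem \ref{thm:dense}(4), $\|Df^n|_{E^u}\|$ is uniformly comparable to $|\lambda|^n$. By (F3) the leaves of $W^{cs}$ are uniformly $C^{r+1}$, and $H^u$ is constant on them. By Proposition \ref{prop:leb}, $S^u_x=a(x)\,dt$ with $a$ continuous and positive. So the derivative of $H^u$ along $W^u(x)$ with respect to arc length is $\pm\Delta(x,\cdot)/a(x)$. It does not vanish, and it is uniformly $C^\infty$ by (F1). By (F4), $H^u$ is $C^r$. The same argument applies to $H^s$.
\end{proof}

\subsection{Joint integrability in the symplectic case}
From now on $f$ preserves $\omega$, and $\varepsilon$ is so small that $H$ is $C^4$. The flows $u_t$ and $s_r$ are then generated by $C^3$ vector fields $X^u$ and $X^s$. For $|t|\geq 1$, write $u_t=f^n\circ u_{\lambda^{-n}t}\circ f^{-n}$ with $n=\lceil\log|t|/\log|\lambda|\rceil$. From \eqref{eq:drift} with $D=1$ and the boundedness of $H^*-P^*$ we get, for all $t$ and $r$,
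\begin{equation}\label{eq:log}
|u_tx-x-te^u|\le C\log(2+|t|),\qquad|s_rx-x-re^s|\le C\log(2+|r|).
\end{equation}

\begin{lemma}\label{lem:commute}
The flows $u_t$ and $s_r$ commute and preserve $\omega$.
\end{lemma}

\begin{proof}
Define vector fields on $\TT^d$ by $\omega(Y^s,\cdot)=dH^u$ and $\omega(Y^u,\cdot)=dH^s$. They are symplectic. By invariance of $\omega$, the symplectic orthogonal of $E^*$ is $E^*\oplus E^c$ for $*=s,u$. So $Y^*$ spans $E^*$. The function
$$b=\omega(Y^s,Y^u)=dH^u(Y^u)=-dH^s(Y^s)$$
does not vanish, and
$$X^u=Y^u/b,\qquad X^s=-Y^s/b,\qquad\omega(X^s,X^u)=-1/b .$$
Since $f^*dH^u=\lambda\,dH^u$ and $f^*dH^s=\lambda^{-1}dH^s$, the function $b$ is $f$-invariant. Being continuous, it is constant on stable and unstable leaves. Hence $[X^s,X^u]=-b^{-2}[Y^s,Y^u]$. Up to sign, $[Y^s,Y^u]$ is the Hamiltonian vector field of $b$. So $[X^s,X^u]$ vanishes wherever $db=0$.

Let $K$ be the set where $b$ attains its maximum, or the set where it attains its minimum. It is invariant under both flows, and the bracket vanishes on it. So $Ds_r(X^u)=X^u\circ s_r$ on $K$, and the flows commute on $K$. For $x$ in the lift of $K$, the surface $\Sigma(r,t)=s_ru_tx$ thus has partial derivatives $X^s$ and $X^u$. Let $\Sigma_0(r,t)=x+re^s+te^u$. Then
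$$\int_{[0,T]^2}\Sigma^*\omega=-\frac{T^2}{b(x)},\qquad\int_{[0,T]^2}\Sigma_0^*\omega=T^2\omega(e^s,e^u).$$
The two boundary curves have length $O(T)$, and by \eqref{eq:log} they are pointwise $O(\log T)$ apart. The straight-line homotopy between them has area $O(T\log T)$. By Stokes' theorem the two integrals differ by $O(T\log T)$. Therefore $b(x)=-1/\omega(e^s,e^u)$.

So the maximum and the minimum of $b$ agree, and $b$ is constant. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $k\geq2$. If $H$ is $C^{k+2}$ and \eqref{eq:eps} holds, then
$$\|Du_t\|_{C^{k-1}}\le C(1+|t|)^{C_k\varepsilon},$$
where $C_k$ depends only on $k$ and $\lambda$.
\end{lemma}

\begin{proof}
Parametrize the center leaves by $P^c$. The maps between center leaves induced by $f^{\pm1}$, and by $u_t$ for $|t|\le1$, have uniformly bounded derivatives of orders $1,\dots,k$. By the chain rule, the $j$-th center derivative of $f^n$ is a sum over $i<n$ of terms
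$$Df^{n-i-1}|_{E^c}\cdot(\text{a polynomial in the center derivatives of $f^i$ of order}<j).$$
These polynomials have bounded coefficients and degree at most $j$. By induction on $j$, the center derivatives of $f^{n}$ of order at most $k$ are $O(e^{C_k'\varepsilon n})$, and likewise for $f^{-n}$. The formula $u_t=f^n\circ u_{\lambda^{-n}t}\circ f^{-n}$ gives the required bound along center leaves.

The maps $(r,\tau,v)\mapsto s_ru_\tau c_vx$, for $x\in\TT^d$, are $C^k$ charts near the origin, uniformly in $x$. By Lemma \ref{lem:commute}, in the charts at $x$ and $u_tx$ the map $u_t$ is the identity in $(r,\tau)$ times its restriction to $W^c(x)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:precise} and Theorem \ref{thm:intro}}
We linearize the flow $u_t$ by averaging along its orbits, a device familiar from Herman's work on circle diffeomorphisms \cite{He}. In higher dimension one must also prove that the averages are invertible.

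Up to a common factor, the coordinates of $e^u$ are rationally independent algebraic numbers. By Liouville's inequality $e^u$ is Diophantine. So there is $a\in(0,1/4)$, depending only on $L$, such that $\{te^u:0\le t\le\sqrt T\}$ is $T^{-a}$-dense in $\TT^d$ for large $T$. We take $f$ so close to $L$ that
$$\kappa:=C_2\varepsilon<\frac a{10d}.$$
For large $T$ define
$$\Psi_T(x)=\frac1T\int_0^T(u_\tau x-\tau e^u)\,d\tau,\qquad j_T=\det D\Psi_T .$$
The map $\Psi_T$ descends to a map of $\TT^d$ homotopic to the identity. By Lemma \ref{lem:growth}, $\|D\Psi_T\|_{C^1}\le CT^\kappa$. We have the identity
$$\Psi_T(u_tx)-\Psi_T(x)-te^u=\frac1T\int_0^t(u_{T+\tau}x-u_\tau x-Te^u)\,d\tau .$$
With \eqref{eq:log} and Lemma \ref{lem:growth}, it gives
\begin{equation}\label{eq:almost}
\|\Psi_T\circ u_t-\Psi_T-te^u\|_{C^1}\le CT^{-1/2+\kappa}\qquad(0\le t\le\sqrt T).
\end{equation}
Since $\det Du_t=1$, it follows that
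\begin{equation}\label{eq:jac}
|j_T\circ u_t-j_T|\le CT^{-1/2+d\kappa}\qquad(0\le t\le\sqrt T).
\end{equation}
Let $O_T(x)=\{u_tx:0\le t\le\sqrt T\}$. By \eqref{eq:almost}, the set $\Psi_T(O_T(x))$ is $2T^{-a}$-dense for every $x$.

\medskip
\textbf{Step 1: $1/2<j_T<2$ for large $T$.}
Let $h=j_T(x)\in[1/2,2]$ be a value of $j_T$, and let $U_h=\{|j_T-h|<1/20\}$. We claim that $\Psi_T(U_h)=\TT^d$.

Let $x'\in O_T(x)$. By \eqref{eq:jac}, $j_T(x')=h+o(1)$, so $\|D\Psi_T(x')^{-1}\|\le CT^{(d-1)\kappa}$. Put $\rho=T^{-a+d\kappa}$, and note that $\rho T^{d\kappa}\to0$. On the ball $B(x',\rho)$, both $j_T-j_T(x')$ and $D\Psi_T(x')^{-1}D\Psi_T-\mathrm{Id}$ are $O(\rho T^{d\kappa})$. So this ball lies in $U_h$. By the inverse function theorem, its image contains the ball about $\Psi_T(x')$ of radius
$$C^{-1}\rho\,T^{-(d-1)\kappa}=C^{-1}T^{-a+\kappa}>2T^{-a}.$$
These balls cover $\TT^d$, which proves the claim. The area formula now gives $m(U_h)\ge1/3$.

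Since $\int j_T\,dm=1$, the function $j_T$ takes the value $1$. If it also took a value outside $(1/2,2)$, it would take four values in $[1/2,2]$ at mutual distance at least $1/6$. The four sets $U_h$ would be disjoint, which is impossible.

\medskip
\textbf{Step 2: a $C^1$ conjugacy.}
By Step 1, $\Psi_T$ is a covering of degree one, hence a diffeomorphism. Its inverse is $CT^{(d-1)\kappa}$-Lipschitz. So $O_T(x)$ is $CT^{-a+d\kappa}$-dense.

The periodic map $g_T=\Psi_{2T}-\Psi_T$ is $CT^\kappa$-Lipschitz. By \eqref{eq:almost} it varies by $O(T^{-1/2+\kappa})$ on $O_T(0)$. Therefore
\begin{equation}\label{eq:osc}
\|g_T-g_T(0)\|_{C^0}\le CT^{-a/2}.
\end{equation}
Recall the interpolation inequality $\|g\|_{C^k}\le C\|g\|_{C^0}^{1/2}\|g\|_{C^{2k}}^{1/2}$. For $k=1$ it gives $\|g_T-g_T(0)\|_{C^1}\le CT^{-a/4+\kappa/2}$, which is summable over $T=2^n$. So $\Psi_{2^n}-\Psi_{2^n}(0)$ converges in $C^1$ to a map $\Psi$. It is homotopic to the identity and $\det D\Psi\ge1/2$, so it is a diffeomorphism. By \eqref{eq:almost}, $\Psi\circ u_t=\Psi+te^u$.

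The map $F=\Psi\circ f\circ\Psi^{-1}$ satisfies $F(x+te^u)=F(x)+\lambda te^u$. So the periodic map $F-L$ is constant along a line which is dense in $\TT^d$, and hence is constant. Since $1$ is not an eigenvalue of $L$, a translation conjugates $F$ to $L$.

\medskip
\textbf{Step 3: smoothness.}
The space $V^c$ consists of the vectors which grow more slowly than $|\lambda|^{|n|}$ under $L^n$ in both time directions. Hence $D\Psi(E^c)=V^c$, and $\|Df^n|_{E^c}\|$ is bounded. So \eqref{eq:eps} holds for \emph{every} $\varepsilon>0$. By Lemma \ref{lem:reg}, $H$ is $C^\infty$. By Lemma \ref{lem:growth}, for every $k$ we have $\|D\Psi_T\|_{C^{2k-1}}=O(T^{a/4})$. Interpolating with \eqref{eq:osc} gives $\|g_T-g_T(0)\|_{C^k}=O(T^{-a/8})$. Thus the convergence in Step 2 holds in every $C^k$, and $\Psi$ is a $C^\infty$ diffeomorphism.

We have shown that (2) of Proposition \ref{prop:precise} holds whenever (1) fails. Conversely, a smooth conjugacy carries $E^c$ to $V^c$, so under (2) the foliation $W^c$ is smooth and (1) fails. \qed

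\end{document}
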